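\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\hat{h}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\PrePer}{\operatorname{PrePer}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{Logarithmic bounds for finite orbits \\ over number fields and function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial of degree $d\ge2$ over a number field $K$, and let $s$ be the number of places that are archimedean or of bad reduction. We prove unconditionally that, once the height of $f$ exceeds a fixed power of $2s$, every finite orbit of $f$ in $K$ has $O(\log 2s)$ elements. The previous bound was $O(s\log s)$, and the logarithm is best possible. The proof rests on a strong form of the Morton--Silverman conjecture over function fields. Over a complex curve of gonality $\gamma$, a rational map that is neither isotrivial nor Latt\`es has rational finite orbits of size $O(\log 2\gamma)$, and at most $(\log\gamma)^{1+o(1)}$ rational preperiodic points in all. The constants depend only on $d$. We obtain this by comparing an analytic lower bound for the genus of the curve with an algebraic upper bound.
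\end{abstract}

\subjclass{11G50, 14F18, 14H51, 37P05, 37P35}
\keywords{Preperiodic points, uniform boundedness, gonality, Runge's method}

\maketitle

\section{Introduction}

Fix an integer $d\ge2$. For a field $K$ and a rational map $f\in K(z)$ of degree $d$, the \emph{orbit} of $x\in\PP^1(K)$ is the set $\{x,f(x),f^2(x),\dots\}$. The points with finite orbit are called \emph{preperiodic}, and they form a set $\PrePer(f,K)$. In dimension one, the conjecture of Morton and Silverman \cite{MS} reads as follows.

\begin{conjecture}\label{C:MS}
For number fields $K$, the size of $\PrePer(f,K)$ is bounded in terms of $d$ and $[K:\Q]$.
\end{conjecture}

For quadratic polynomials there is a precise prediction, due to Flynn, Poonen, and Schaefer \cite{FPS}.

\begin{conjecture}\label{C:FPS}
For $t\in\Q$, every cycle of $z^2+t$ in $\Q$ has length at most $3$.
\end{conjecture}

Lengths $4$ and $5$ were excluded in \cite{Morton} and \cite{FPS}, and length $6$ conditionally in \cite{Stoll}. Fu and Stoll \cite{FS} deduced from Conjecture~\ref{C:FPS} that a rational number is preperiodic for $z^2+t$ for at most seven $t\in\Q$. What keeps such results conditional is the lack of control over long orbits.

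Zhang \cite{Zhang} recently proved uniform boundedness over each fixed number field for the family $z^d+t$ with $d\ge4$. Looper \cite{Looper} proved it for all polynomials, assuming the $abcd$ conjecture. For general maps, the unconditional bounds depend on the number $s$ of bad places. The best of them have order $s\log s$, and are due to Benedetto \cite{Benedetto} for polynomials and to Yap \cite{Yap} for rational maps.

We show that, for the orbits of polynomials, the true order of magnitude is $\log s$. A polynomial $f\in\bar\Q[z]$ of degree $d$ is conjugate to one of the form
\begin{equation}\label{E:normal}
 (z-r_1)\cdots(z-r_d),\qquad r_1+\dots+r_d=0 .
\end{equation}
The $r_j$ are unique up to order and a common root of unity. Let $\fh(f)$ be the absolute logarithmic Weil height of $(1:r_1:\dots:r_d)$.

\begin{theorem}\label{T:NF}
There is a constant $C=C(d)$ with the following property. Let $K$ be a number field and let $f\in K[z]$ have degree $d$. Let $s$ be the number of places of $K$ that are archimedean or at which $f$ does not have potentially good reduction. If $\fh(f)>(2s)^C$, then every finite orbit of $f$ in $K$ has at most $C\log(2s)$ elements.
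\end{theorem}

Since $[K:\Q]\le2s$, for each $s$ the height condition excludes only finitely many $\bar\Q$-conjugacy classes, even when $K$ varies. The order $\log s$ is optimal, and the statement is false without a height condition. Theorem~\ref{T:NF} concerns individual orbits, and its bound still depends on $s$; we do not prove Conjecture~\ref{C:MS} or Conjecture~\ref{C:FPS}.

A version of Runge's method reduces Theorem~\ref{T:NF} to a geometric statement: every curve that parametrizes polynomials with a long orbit of small height has exponentially large degree. We have no control over which curves occur, so this must be uniform in the curve. We prove it for rational maps, and with the gonality in place of the degree.

Let $B$ be a smooth projective connected complex curve and let $K=\C(B)$. For $f\in K(z)$, let $h(f)$ be the degree of the map $B\to\PP^{2d+1}$ given by the coefficients. Let $h_{\min}(f)$ be the least value of $h$ on the $\mathrm{PGL}_2(K)$-conjugates of $f$, and let $\hh_f(x)=\lim d^{-n}\deg f^n(x)$. The map $f$ is \emph{isotrivial} if it is conjugate over $\bar K$ to a map in $\C(z)$. Otherwise $h_{\min}(f)\ge1$.

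\begin{theorem}\label{T:FF}
There is a constant $C=C(d)$ with the following property. Let $B$ have gonality $\gamma$, and let $f\in K(z)$ be a map of degree $d$ that is neither isotrivial nor a Latt\`es map. Then
\begin{enumerate}[\upshape(1)]
\item every finite orbit of $f$ in $\PP^1(K)$ has at most $C\log(2\gamma)$ elements;
\item $\#\PrePer(f,K)\le C\log(2\gamma)\,(\log\log(16\gamma))^{C}$;
\item $\hh_f(x)\ge(2\gamma)^{-C}h_{\min}(f)$ for every $x\in\PP^1(K)$ with infinite orbit.
\end{enumerate}
\end{theorem}

Part (1) is sharp up to the constant, and part (2) up to the power of $\log\log$. In particular, the analogue of Conjecture~\ref{C:MS} over complex function fields holds for all these maps. That analogue was proved for $z^d+t$ by Doyle and Poonen \cite{DP}, for one-parameter families by Ji and Xie \cite{JX}, and for polynomials under the $abcd$ conjecture in \cite{Looper}.

As in \cite{DP} and \cite{JX}, we bound the gonality by way of the genus $g$ of $B$. The proof has two parts. The analytic part shows that an orbit of length $n$ and small height forces $g/h(f)$ to be at least of order $n$. The reason is that a critical value is tangent to the orbit each time the orbit meets the critical point, while a second main theorem limits the number of tangencies. The algebraic part uses multiplier ideals to cut out the curve transversally by equations of low degree. It bounds $g/h(f)$ by a multiple of $\log 2\gamma$.

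Section~\ref{S:NF} deduces Theorem~\ref{T:NF} from Theorem~\ref{T:FF}. Section~\ref{S:heights} collects facts about heights. Sections~\ref{S:analytic} and~\ref{S:algebraic} contain the two parts of the proof of Theorem~\ref{T:FF}, and Section~\ref{S:sharp} discusses sharpness. Constants implied by $\ll$ and $O$ depend only on $d$, unless indicated otherwise.

\section{Proof of Theorem \ref{T:NF}}\label{S:NF}

In this section we assume Theorem~\ref{T:FF}. After an extension of degree at most $(d-1)\,d!$, which multiplies $s$ by a bounded factor, we may suppose that $f$ has the form \eqref{E:normal} with $r_j\in K$. Let $|\cdot|_v$ be the standard absolute value at $v$ raised to the power $[K_v:\Q_v]/[K:\Q]$. Put $\rho_v=\max(1,|r_1|_v,\dots,|r_d|_v)$, so that $\fh=\fh(f)=\sum_v\log\rho_v$. Every preperiodic $x\in K$ satisfies
\begin{equation}\label{E:bounded}
 |x|_v\le\max(1,|3|_v)\,\rho_v ,
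\end{equation}
since larger points escape to infinity.

At a place of potentially good reduction, $f$ is conjugate by a translation to a monic polynomial with integral coefficients, and hence $\rho_v\le|d|_v^{-1}$. These places contribute at most $\log d$ to $\fh$. So if $\fh>2\log d$, there is a place $v$ with
\begin{equation}\label{E:bigplace}
 \log\rho_v\ge \fh/(2s).
\end{equation}

Like Benedetto \cite{Benedetto}, we use the splitting of the filled Julia set at this place. Near each of the pieces, $f$ has degree at most $d-1$. We exploit this loss of degree to construct an auxiliary polynomial, in the manner of Runge. The \emph{norm} of an integer polynomial is the sum of the absolute values of its coefficients.

\begin{lemma}\label{L:runge}
There are a constant $C_1=C_1(d)$ and an integer $L\ll\log2s$ such that the following holds when $\fh>(2s)^{C_1}$. For every preperiodic $x\in K$ there is a nonzero $F\in\Z[z_0,\dots,z_{L-1}]$, of degree less than $d$ in each variable and of norm at most $\exp((2s)^{C_1})$, with
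\[ F\bigl(x,f(x),\dots,f^{L-1}(x)\bigr)=0 . \]
\end{lemma}

\begin{proof}
Fix $v$ as in \eqref{E:bigplace}, and write $\rho=\rho_v$ and $x_i=f^i(x)$. Since $\sum r_j=0$, the set of roots has $v$-adic diameter at least $\rho/d^2$. So the roots fall into two nonempty groups at distance at least $\rho/d^3$ from each other. Let $R$ be the resultant of the corresponding monic factors of $f$. Each $x_i$ has distance $\gg\rho$ from one of the groups. Call the factor belonging to that group $B_i$, call the other one $A_i$, and put $a_i=\deg A_i\le d-1$. From $A_i(x_i)B_i(x_i)=x_{i+1}$ and \eqref{E:bounded} we get
\begin{equation}\label{E:Asmall}
 |A_i(x_i)|_v\ll\rho^{\,a_i-(d-1)} .
\end{equation}

Now regard the $r_j$ as indeterminates. We work in the graded ring
\[ \Z[r_1,\dots,r_d,R^{-1},z_0,\dots,z_L], \]
where the $r_j$ and $z_i$ have degree $1$. Put $m=dL+2s(dL+1)$. For each $i<L$ we define a linear operation on this ring.

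Write $A=A_i(z_i)$ and $B=B_i(z_i)$. There are homogeneous elements $U$, $V$ with $UA+VB=1$. Then $W=V\sum_{k<m}(UA)^k$ satisfies $Wf(z_i)\equiv A \pmod{A^m}$. Given $G=G_0$, define $c_j$, $q_j$ and $G_j$ by
\[ G_j=c_j+Aq_j,\qquad \deg_{z_i}c_j<a_i,\qquad G_{j+1}=Wq_j . \]
Then
\begin{equation}\label{E:rewrite}
 G=\sum_{j<m}c_jf(z_i)^j+A^mq
\end{equation}
for some $q$. The operation replaces $G$ by $\sum_{j<m}c_jz_{i+1}^j$. If $G$ is homogeneous of degree $\delta$, then so is each term of \eqref{E:rewrite}. Hence the new element has components of degree at most $\delta$. Its degrees in $z_0,\dots,z_{i-1}$ have not increased.

Apply these operations for $i=0,\dots,L-1$ to each of the $d^L$ monomials in $z_0,\dots,z_{L-1}$ with exponents less than $d$. A multiplication by $W$ adds $O(m)$ to the exponent of $R$ in the denominator, and also to the degree and the logarithmic norm of the numerator. A division by $A$ does not raise the degree of the numerator, and adds at most a constant times that degree to the logarithmic norm. There are $O(Lm)$ such steps, and $L\le m$. So all these quantities stay bounded by $m^{O(1)}$, for the elements $q$ as well.

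The final expressions have degree at most $d-2$ in each of $z_0,\dots,z_{L-1}$. After clearing a common denominator, they involve at most $(d-1)^Lm^{O(1)}$ monomials. Choose $L\ll\log2s$ so that this number is at most $d^L/2$. By Siegel's lemma there is a nonzero integer combination $F$ of the original monomials, of logarithmic norm $m^{O(1)}$, whose final expression is zero.

The value $\Phi=F(x_0,\dots,x_{L-1})$ is therefore the sum of the values of the discarded terms $A^mq$. The components of $q$ have degree at most $dL-a_im$, and $|R|_v\gg\rho^{\deg R}$. So \eqref{E:bounded}, \eqref{E:bigplace} and \eqref{E:Asmall} give
\[ \log|\Phi|_v\le\bigl(dL-(d-1)m\bigr)\log\rho+m^{O(1)}\le-(dL+1)\fh+m^{O(1)} . \]
By \eqref{E:bounded}, the sum of $\log|\Phi|_w$ over the other places is at most $dL\fh+m^{O(1)}$. If $\Phi\ne0$, the product formula yields $\fh\le m^{O(1)}\le(2s)^{O(1)}$.
\end{proof}

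We view the space of pairs $(r,z)$ with $\sum r_j=0$ as $\A^d$, so that each $f^i(z)$ is a polynomial function on $\A^d$. The next lemma shows that the relations just found are independent of one another.

\begin{lemma}\label{L:escape}
There is a constant $C_2=C_2(d)$ with the following property. Let $Y\subset\A^d_\C$ be irreducible, of positive dimension and of degree at most $M$. Suppose that at some point of $Y$ the orbit of $z$ has more than $C_2\log2M$ elements. Let $k\ge C_2\log2M$, and let $F\neq0$ have degree less than $d$ in each variable. Then $F(f^k(z),\dots,f^{k+L-1}(z))$ does not vanish identically on $Y$.
\end{lemma}

\begin{proof}
Taking linear sections through the given point, we may assume that $Y$ is a curve. Its gonality is at most $M$. We claim that there is a place $v$ of $\C(Y)$ with
\begin{equation}\label{E:escape}
 |f^k(z)|_v>\max(1,|r_1|_v,\dots,|r_d|_v).
\end{equation}
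If $r$ is constant on $Y$, any pole of $z$ will do. Otherwise $f$ is not isotrivial, and a polynomial is never a Latt\`es map. By Theorem~\ref{T:FF}(1), the orbit of $z$ over $\C(Y)$ is infinite. So $\hh_f(f^k(z))\ge d^k(2M)^{-C}$ by Theorem~\ref{T:FF}(3). If \eqref{E:escape} failed at every place, we would have $\deg f^k(z)\le M$, and hence $\hh_f(f^k(z))\ll M$. This is impossible when $C_2$ is large.

By \eqref{E:escape}, $|f^{k+i}(z)|_v=|f^k(z)|_v^{d^i}$ for all $i\ge0$. Since expansions in base $d$ are unique, the monomials of $F$ have distinct absolute values at $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:NF}]
Assume that $\fh>(2s)^{C_1}$, and let $x\in K$ have a finite orbit of size $n$. Put $P=(r,x)\in\A^d$. We construct integer polynomials $G_1,\dots,G_d$ on $\A^d$, vanishing at $P$, such that $G_1=\dots=G_j=0$ has dimension $d-j$ at $P$.

Suppose that $G_1,\dots,G_j$ are given, with $j<d$. Let $M_j$ be the product of their degrees, with $M_0=1$. If $n\le C_2\log2M_j$, we stop. Otherwise put $k=\lceil C_2\log2M_j\rceil$, apply Lemma~\ref{L:runge} to the point $f^k(x)$, and set
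\[ G_{j+1}=F\bigl(f^k(z),\dots,f^{k+L-1}(z)\bigr). \]
By B\'ezout's theorem and Lemma~\ref{L:escape}, $G_{j+1}$ does not vanish on any component through $P$ of $G_1=\dots=G_j=0$.

We have $\deg G_{j+1}\le d^{k+L}$, so $\log2M_{j+1}\ll\log2M_j+\log2s$. Thus $\log 2M_j\ll\log2s$ for all $j\le d$, and the degrees and logarithmic norms of all the $G_j$ are at most $(2s)^{O(1)}$. If we stop at some stage, then $n\ll\log2s$. If not, then $P$ is an isolated common zero of $G_1,\dots,G_d$. The arithmetic B\'ezout inequality \cite[\S2.2]{KPS} bounds the height of an isolated common zero of $d$ integer polynomials on $\A^d$, with degrees and logarithmic norms at most $D\ge2$, by $D^{O(1)}$. Hence $\fh\le(2s)^{O(1)}$ in this case.
\end{proof}

\section{Properties of heights over function fields}\label{S:heights}

From now on $K=\C(B)$, where $B$ has genus $g$, and $f\in K(z)$ has degree $d$. We write $h=h(f)$ and $\hh=\hh_f$. Degrees and heights of points over $\bar K$ are normalized relative to $K$. Passing to a finite extension multiplies all of them by its degree. We use the standard estimate $|\hh(x)-\deg x|\ll h$ throughout.

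For a place $v\in B$, let $\delta_v(x,y)=\ord_v(\tilde x\wedge\tilde y)$, where $\tilde x,\tilde y$ are homogeneous coordinates of $x,y$ that are primitive at $v$. This is the order of contact of $x$ and $y$ at $v$. We have
\[ \delta_v(x,y)\ge\min\bigl(\delta_v(x,z),\delta_v(y,z)\bigr),\qquad \sum_v\delta_v(x,y)=\deg x+\deg y\quad(x\ne y). \]
Let $F$ be a homogeneous lift of $f$ that is primitive at $v$, and let $\ell_v$ be the order of its resultant. Then $\sum_v\ell_v=2dh$ and $0\le\ord_vF(\tilde x)\le\ell_v$. The form $F(\tilde x)\wedge F(\tilde y)$ in $\tilde x$ is divisible by $\tilde x\wedge\tilde y$, and by its square if $y$ is a critical point. So Gauss's lemma gives
\begin{equation}\label{E:lip}
 \delta_v(f(x),f(y))\ge\delta_v(x,y)-2\ell_v,\qquad
 \delta_v(f(x),f(c))\ge2\delta_v(x,c)-2\ell_v
\end{equation}
for every critical point $c$. Finally, recall that the Latt\`es maps form a Zariski closed subset of the space of maps of degree $d$.

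\begin{lemma}\label{L:crit}
Suppose that $f$ is not a Latt\`es map, and let $y_1,y_2,y_3\in\PP^1(\C)$ be distinct. Then $h\ll\sum_c\hh(c)+\sum_j\hh(y_j)$, where $c$ runs over the critical points.
\end{lemma}

\begin{proof}
We may assume that the $y_j$ are $0,1,\infty$ and that the critical points are rational. First let $f_0\in\bar\Q(z)$ be a non-Latt\`es map. By Ingram's theorem \cite[Thm.~1]{Ingram}, its moduli height is $\ll1+\sum_c\hh_{f_0}(c)$. By \cite[p.~103]{Silverman}, the same bound holds for the height of the coefficients of some conjugate $\phi f_0\phi^{-1}$. The Weil heights of the points $\phi(y_j)$, and hence the heights of $\phi$ and of $f_0$, are then
\[ \ll1+\sum_c\hh_{f_0}(c)+\sum_j\hh_{f_0}(y_j). \]

If $B$ and $f$ are defined over $\bar\Q$, apply this to the fibers $f_t$, divide by the height of $t$, and let that height tend to infinity. By the specialization theorem \cite[Thm.~4.1]{CS}, the quotients converge to the corresponding heights over $K$.

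In general, the data are defined over a finitely generated $\bar\Q$-algebra. For given $k$, a general specialization to $\bar\Q$ is not Latt\`es and preserves $h$ and the degrees of all $f^k(c)$ and $f^k(y_j)$. It changes the canonical heights by $O(d^{-k}h)$, so it suffices to take $k$ large.
\end{proof}

The next lemma is a form of the energy estimates of Baker \cite{Baker} and of Favre and Rivera-Letelier \cite{FRL}. Given $N\ge2$, put $T=2\lceil\log_dN\rceil$ and
\[ e_v(x,y)=\max\bigl(\delta_v(x,y)-T\ell_v,0\bigr),\qquad
   E_v(X)=\sum_{x,y\in X,\ x\ne y}e_v(x,y). \]

\begin{lemma}\label{L:energy}
Let $X\subset\PP^1(K)$ consist of at most $N$ points, each with $\hh\le h/N$. Then
\begin{enumerate}[\upshape(1)]
\item $\sum_vE_v(X)\ll hN\log N$;
\item $\sum_v\sum_{x\in X}e_v(x,c)\ge\#X\cdot\hh(c)-O(h\sqrt N\log N)$ for every $c\in\PP^1(K)\setminus X$.
\end{enumerate}
\end{lemma}

\begin{proof}
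The Arakelov--Green function of $f$ at $v$ is $g_v(x,y)=\delta_v(x,y)+\phi_v(x)+\phi_v(y)$, where
\[ \phi_v(x)=\frac{\ell_v}{2d(d-1)}-\sum_{k\ge0}d^{-k-1}\ord_vF\bigl(\widetilde{f^k(x)}\bigr). \]
We use two of its properties; see \cite[Ch.~10]{BR} and \cite[\S4]{FRL}. First, $\sum_vg_v(x,y)=\hh(x)+\hh(y)$ for $x\ne y$. Second, $\phi_v$ extends continuously to the Berkovich line, and $g_v$ is a positive semidefinite kernel on the nonclassical points. Indeed, it is the energy pairing of the measures $[\xi]-\mu_f$, where $\mu_f$ is the canonical measure.

The function $\ord_vF(\tilde x)$ takes the same value at $x$ and $y$ when $\delta_v(x,y)\ge\ell_v$. So by \eqref{E:lip}, $\phi_v$ varies by at most $\ell_v/N$ on the ball $\{y:\delta_v(x,y)\ge T\ell_v\}$. Let $\xi_x$ be the Berkovich point of this ball, which is the Gauss point if $\ell_v=0$. Then
\[ g_v(x,y)=g_v(\xi_x,\xi_y)+e_v(x,y)+O(\ell_v/N),\qquad g_v(\xi_x,\xi_x)\ll T\ell_v . \]
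Put $Q_v=\sum_{x,y\in X}g_v(\xi_x,\xi_y)\ge0$. Summing over pairs and places gives
\[ \sum_v\bigl(Q_v+E_v(X)\bigr)\ll hNT, \]
which proves (1). By the Cauchy--Schwarz inequality, $\sum_{x\in X}g_v(\xi_x,\xi_c)\ll(Q_vT\ell_v)^{1/2}$. The sum of this over $v$ is $\ll h\sqrt N\,T$. Since $\sum_v\sum_xg_v(x,c)\ge\#X\cdot\hh(c)$, we get (2).
\end{proof}

\begin{lemma}\label{L:tower}
Let $h\ge1$, and let $K'/K$ be an extension of degree $D$ and genus $g'$. Put $h'=Dh$.
\begin{enumerate}[\upshape(1)]
\item If $K'$ is generated by a critical point, then $g'/h'\ll g/h+1$.
\item If $K'$ is generated by points with $\hh\le h/D$, then $g'/h'\ll g/h+\log2D$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $K'=K(x)$, with $D\ge2$. A place over $v$ with ramification index $e$ gives $e$ conjugates of $x$ that have pairwise contact at least $1/e$. They contribute at least $e-1$ to the sum of $\delta_v$ over ordered pairs of distinct conjugates. So the degree of the ramification divisor is at most the total contact of the conjugates. For a critical point this is $\ll h$, and (1) follows from the Riemann--Hurwitz formula.

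In case (2), the places with $\ell_v>0$ contribute at most $2dhD$ to the ramification. The others contribute $\ll hD\log D$, by Lemma~\ref{L:energy}(1) over a splitting field with $N=D$. Hence $(g'-1)/h'\le(g-1)/h+O(\log D)$. For general $K'$, adjoin the generators one at a time and add these inequalities.
\end{proof}

\section{The analytic part of the proof of Theorem \ref{T:FF}}\label{S:analytic}

We need a truncated second main theorem with moving targets, of the kind proved by Yamanoi \cite{Yamanoi} and McQuillan (see \cite{Gasbarri}). Its error term must be independent of the number of targets, so we give a proof. For a finite set $X\subset\PP^1(K)$, let $S(X)$ be the set of places at which two points of $X$ meet.

\begin{proposition}\label{P:smt}
Let $X\subset\PP^1(K)$ be finite and nonempty, and let $w\in\PP^1(K)\setminus X$. Suppose that all these points have degree at most $H$, where $H\ge1$. Put $m_v=\max_{x\in X}\delta_v(w,x)$. Then for every $\varepsilon>0$,
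\[ \sum_v\max(m_v-1,0)\le\varepsilon H\,\#X+O_\varepsilon\bigl(g+H+\#S(X)\bigr). \]
\end{proposition}

\begin{proof}
The claim is trivial if $\#X\le2$. Otherwise, apply a M\"obius transformation of height $O(H)$ to arrange that $0,1,\infty\in X$. This changes each $\delta_v$ by at most the order at $v$ of the determinant of a primitive matrix for the transformation. These orders add up to $O(H)$, so the change is harmless.

Let $S$ be $S(X)$ together with three more places, and let $Z=\{v:m_v>0\}$. Since $\#Z\ll H\,\#X$, it suffices to prove that
\begin{equation}\label{E:smt}
 \sum_vm_v\le2\deg w+(1+\varepsilon)\#Z+O_\varepsilon(g+\#S).
\end{equation}
Put $U=B\setminus S$ and $U'=U\setminus Z$. Let $\omega$ and $\omega'$ be their hyperbolic area forms, of curvature $-1$. For $t\in U$, let $\lambda_t(z)|dz|$ be the hyperbolic metric of $\PP^1(\C)\setminus X(t)$. On $U'$ define
\[ \varphi(t)=\log\lambda_t(w(t)). \]
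We will show that $\varphi$ is subharmonic, and estimate the total mass of $\mu=\frac1{2\pi}\Delta\varphi$ from both sides.

\smallskip
\emph{Uniformization.} Fix $p\in U'$ and take universal covers $\D\to U'$ and $\D\to U$ that send $0$ to $p$. The inclusion lifts to a map $\tau\colon\D\to\D$ with $\tau(0)=0$. Its derivative has no zeros, and $|\tau'(0)|^2=(\omega/\omega')(p)$.

We uniformize the family of punctured spheres over the cover of $U$ by the Bers fiber space \cite{Bers}. This gives quasiconformal maps $\sigma_t$ of $\C$, for $t\in\D$, with the following properties.
\begin{itemize}
\item $\sigma_t(z)$ is holomorphic in $t$, and $\sigma_0$ is the identity.
\item $\sigma_t$ is conformal on $|z|>1$, and $\sigma_t(z)=z+O(1/z)$ at infinity.
\item With $D_t=\sigma_t(\D)$, the domain $\{(t,z):z\in D_t\}$ is the universal cover of the total space of the family, by a holomorphic map $(t,z)\mapsto(t,\pi(t,z))$ with $\pi(0,0)=w(p)$.
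\end{itemize}
The area theorem gives $|\sigma_t(z)|\le2$ for $|z|\le1$. So $|\sigma_t(z)-z|\le3|t|$ there, by the Schwarz lemma.

Lift $w$ to a holomorphic function $\tilde w$ on $\D$ with $\tilde w(\zeta)\in D_{\tau(\zeta)}$ and $\tilde w(0)=0$. Let $e^{-\psi(\zeta)}$ be the conformal radius of $D_{\tau(\zeta)}$ at $\tilde w(\zeta)$. Then $\psi(0)=0$, and the pullback of $\varphi$ to $\D$ is
\[ \psi+\log2-\log|\partial_z\pi(\tau,\tilde w)| , \]
which differs from $\psi$ by a harmonic function. For $|z|=1$ put
\[ b_z(\zeta)=\sigma_{\tau(\zeta)}(z)-\tilde w(\zeta). \]
Then $e^{\psi(\zeta)}$ is the transfinite diameter of $\{1/b_z(\zeta):|z|=1\}$. The logarithm of the $n$th diameter of this set is continuous in $\zeta$ and is a supremum of harmonic functions. These logarithms decrease to $\psi$. Hence $\psi$ and $\varphi$ are subharmonic.

\smallskip
\emph{The upper bound.} Let $J(p)$ be the mean of $\psi$ on the circle $|\zeta|=\frac12$. We have $0<|b_z|\le4$ and $|b_z(0)|=1$. Harnack's inequality for $\log(4/|b_z|)$ gives $|b_z|\ge1/16$ on this circle. The conformal radius is at least the distance to the boundary, so $J(p)\le\log16$.

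When $|\tau'(0)|$ is small we can do better. As $\tau'$ has no zeros, the theorems of Montel and Hurwitz show that $\tau\to0$ locally uniformly when $\tau'(0)\to0$. Suppose that $3|\tau|\le\delta$ on the disc $|\zeta|\le1-\delta$. Over this disc, $D_{\tau(\zeta)}$ lies between the discs of radii $1-\delta$ and $1+\delta$ about $0$. By the Schwarz lemma, $|\tilde w|\le\frac12+O(\delta)$ on $|\zeta|=\frac12$, and therefore $\psi\le\log\frac43+O(\delta)$ there.

So there is $\theta>0$, depending only on $\varepsilon$, such that $J\le(1+\varepsilon)\log\frac43$ wherever $\omega/\omega'\le\theta$. Combining the two bounds, we have
\[ J\,\omega'\le(1+\varepsilon)\log\tfrac43\cdot\omega'+\theta^{-1}\log16\cdot\omega \quad\text{on } U'. \]

By Jensen's formula, $J(p)$ is the integral of $\log^+(1/|2\zeta|)$ against the lift of $\mu$. This kernel depends only on the hyperbolic distance from $0$, and its integral against hyperbolic area is $2\pi\log\frac43$. Unfolding gives $\int_{U'}J\,\omega'=2\pi\log\frac43\cdot\mu(U')$. By the Gauss--Bonnet formula,
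\[ \mu(U')\le(1+\varepsilon)\#Z+O_\varepsilon(g+\#S). \]

\smallskip
\emph{The lower bound.} Let $t$ be a local coordinate at $v\in S\cup Z$. The mean of $\varphi$ on $|t|=r$ is convex in $\log r$. Let $\alpha_v$ be the limit, as $r\to0$, of its quotient by $\log(1/r)$. Green's formula gives $\mu(U')=\sum_v\alpha_v$.

Choose $x\in X$ with $\delta_v(w,x)=m_v$, and two of the points $0,1,\infty$ that differ from $x(v)$. Compare $\lambda_t$ with the metric of the sphere punctured at these three points. If $\chi\le1$ is the chordal distance from $w(t)$ to $x(t)$, we get
\[ \lambda_t(w)\,(1+|w|^2)\ge\frac{\beta}{\chi\log(2/\chi)} \]
near $v$, for some $\beta>0$. Hence $\alpha_v\ge m_v-2\max(-\ord_vw,0)$. Thus $\mu(U')\ge\sum_vm_v-2\deg w$, and \eqref{E:smt} follows.
\end{proof}

We apply this with a critical value as $w$.

\begin{proposition}\label{P:genus}
Suppose that $h\ge1$ and that $f$ is not a Latt\`es map. Let $X\subset\PP^1(K)$ be a set of $N$ points with $\hh\le h/(dN)$, three of which are constant. Then
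\begin{enumerate}[\upshape(1)]
\item $N/\log N\ll1+g/h$;
\item $N\ll1+g/h$ if $X=\{x,f(x),\dots,f^{N-1}(x)\}$ for some $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $N$ is large. By Lemma~\ref{L:crit}, there is a critical point $c$ with $\hh(c)\ge\eta h$, where $\eta=\eta(d)>0$. By Lemma~\ref{L:tower}(1), we may assume that $c$ is rational. Comparing heights shows that $c\notin X$ and $f(c)\notin f(X)$. For $X'\subset X$ put
\[ \Sigma(X')=\sum_v\max_{x\in X'}e_v(x,c), \]
with $\Sigma(\emptyset)=0$. If the integer $e_v(x,c)$ is positive, then \eqref{E:lip} gives
\[ \delta_v(f(x),f(c))-1\ge e_v(x,c)-2\ell_v . \]
So Proposition~\ref{P:smt}, applied to $f(X')$ and $w=f(c)$ with $H\ll h$ and a suitable $\varepsilon=\varepsilon(d)$, yields
\begin{equation}\label{E:key}
 \Sigma(X')\le\tfrac14\eta h\,\#X'+O\bigl(g+h+\#S(f(X'))\bigr).
\end{equation}
We must choose $X'$ so that its points rarely meet. We will use that $e_v(x,y)\ge\min(e_v(x,c),e_v(y,c))$.

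(1) Put each point of $X$ in $X'$ independently with probability $p$. A maximum of nonnegative numbers is at least their sum minus the sum of their pairwise minima. So by Lemma~\ref{L:energy}, the expected value of $\Sigma(X')$ is at least
\[ p\sum_v\sum_{x\in X}e_v(x,c)-p^2\sum_vE_v(X)\ge\tfrac12\eta hpN-O(hp^2N\log N). \]
There are at most $2dh$ places with $\ell_v>0$, and $e_v=\delta_v$ at the others. So the expected size of $S(f(X'))$ is at most
\[ 2dh+d^2p^2\sum_vE_v(f(X))\ll h+hp^2N\log N. \]
Take expected values in \eqref{E:key}, with $p$ a small constant multiple of $1/\log N$. This gives $hpN\ll g+h$.

(2) Write $x_i=f^i(x)$. Let $M=\lfloor N/3\rfloor$, $q=\lfloor\sqrt N\rfloor$ and $X'=\{x_0,\dots,x_{M-1}\}$, and put
\[ \Delta_v=\max_{i<j\le M}\delta_v(x_i,x_j). \]
Follow a pair that attains this maximum for $q$ steps. By \eqref{E:lip}, $E_v(X)\ge q(\Delta_v-(2q+T)\ell_v)$. Lemma~\ref{L:energy}(1) then gives
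\[ \#S(f(X'))\le\sum_v\Delta_v\ll h\sqrt N\log N. \]
List the numbers $e_v(y,c)$, $y\in X'$, as $\beta_1\ge\beta_2\ge\cdots$. Then $\beta_2\le\Delta_v$ and $\sum_k(k-1)\beta_k\le E_v(X)$, so
\[ \sum_{k\ge2}\beta_k\le N^{1/4}\Delta_v+N^{-1/4}E_v(X). \]
With Lemma~\ref{L:energy}, this shows that $\Sigma(X')\ge\eta hM-O(hN^{3/4}\log N)$. Now \eqref{E:key} gives $hN\ll g+h$.
\end{proof}

\section{The algebraic part of the proof of Theorem \ref{T:FF}}\label{S:algebraic}

Let $\Gamma\subset\A^m$ be an irreducible curve. We say that polynomials $F_1,\dots,F_{m-e}$ \emph{cut out $Y$ along $\Gamma$} if they vanish on $\Gamma$, their differentials are independent at its generic point, and $Y$ is the component of their zero set that contains $\Gamma$. Then $\dim Y=e$. We compactify $\A^m$ as $W=(\PP^1)^m$.

\begin{lemma}\label{L:adjunction}
If $F_1,\dots,F_{m-1}$ cut out $\Gamma$ itself, then its geometric genus satisfies
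\[ 2g(\Gamma)-2\le\sum_{i,j}\deg_{z_j}(F_i)\,\deg(z_j|_\Gamma). \]
\end{lemma}

\begin{proof}
Regard $F_i$ as a section of a line bundle $\mathcal L_i$ on $W$, and put $\mathcal L=K_W\otimes\bigotimes_i\mathcal L_i$. On the closure of $\Gamma$, the form $dF_1\wedge\dots\wedge dF_{m-1}$ is a nonzero section of $T_W\otimes\mathcal L$ tangent to the curve. So it is an $\mathcal L$-valued derivation of the structure sheaf of the curve. In characteristic zero, derivations extend to the normalization \cite{Seidenberg}. Hence $2-2g(\Gamma)+\mathcal L\cdot\Gamma\ge0$, and $K_W\cdot\Gamma\le0$.
\end{proof}

Now fix positive weights $w_j\ge\deg(z_j|_\Gamma)$ and put $\wt(F)=\sum_jw_j\deg_{z_j}F$. A dimension count easily produces further equations for $\Gamma$, but they may vanish to high order. We reduce the order with a multiplier ideal, following the method of Esnault and Viehweg \cite{EV} and of Angehrn and Siu \cite{AS}.

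\begin{lemma}\label{L:cut}
Let $F_1,\dots,F_{m-e}$ cut out $Y$ along $\Gamma$, with $e\ge2$. Let $\Lambda$ be an upper bound for $\sum_i\wt(F_i)$ and for all $w_j$. Suppose that $(z_1,\dots,z_e)\colon Y\to\A^e$ is generically finite of degree $M\ge w_1$. Then there is a polynomial $F$ with $\wt(F)\le(4e^2+e)\Lambda$ such that $F,F_1,\dots,F_{m-e}$ cut out a variety of dimension $e-1$ along $\Gamma$.
\end{lemma}

\begin{proof}
Each maximal minor of the Jacobian matrix of $(G,F_1,\dots,F_{m-e})$ is a derivation in $G$. These derivations span the tangent space of $Y$ at the generic point of $\Gamma$. Each raises the multidegree by at most that of $\prod F_i$. Choose $\partial_1,\dots,\partial_{e-1}$ among them that span the normal space of $\Gamma$ in $Y$ there. Below, the \emph{order} of a polynomial means the order of vanishing along $\Gamma$ of its restriction to $Y$.

\smallskip
\emph{A polynomial of high order.} Fix polynomials $b_1,\dots,b_M$ that form a basis of $\C(Y)$ over $\C(z_1,\dots,z_e)$. For large $k$, consider
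\[ G=\sum_ib_iG_i(z_1,\dots,z_e),\qquad\deg_{z_j}G_i\le3k\Lambda/w_j . \]
These polynomials form a space of dimension at least $M\prod_{j\le e}(3k\Lambda/w_j)\ge3^ek^e\Lambda$, which injects into $\C(Y)$.

The order of $G$ is at least $k$ if $\partial_1^{\alpha_1}\cdots\partial_{e-1}^{\alpha_{e-1}}G$ vanishes on $\Gamma$ whenever $|\alpha|<k$. There are at most $k^{e-1}$ such $\alpha$. Polynomials of multidegree at most $(n_j)$ span a space of dimension at most $\sum w_jn_j+1$ on $\Gamma$. So each $\alpha$ imposes at most $(3e+1)k\Lambda+o(k)$ linear conditions. Since $3^e>3e+1$, for large $k$ we find $G$ of finite order $k'\ge k$ with $\wt(G)\le4ek\Lambda$.

\smallskip
\emph{The multiplier ideal.} For small rational $\varepsilon>0$, consider the $\Q$-divisor
\[ D=(1-\varepsilon)\sum_i\dv F_i+\frac e{k'}\dv G \]
on $W$, where $\dv$ denotes the closure of the affine divisor of zeros. Near a general point $p\in\Gamma$, choose $t_1,\dots,t_{e-1}$ so that the $F_i$ and $t_j$ are part of a coordinate system and define $\Gamma$. Let $\nu$ be the monomial valuation with $\nu(F_i)=k'$ and $\nu(t_j)=1$. Its log discrepancy is $k'(m-e)+e-1$. Since $\nu(G)\ge k'$, this is at most $\nu(D)$ when $\varepsilon$ is small. Hence the multiplier ideal $\cJ(D)$ vanishes on $\Gamma$.

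Next we use the restriction theorem \cite[Thm.~9.5.1]{Laz}. For a smooth hypersurface $V$ not in the support of an effective $\Q$-divisor $D'$, and for $0<\varepsilon\le1$, it says that
\[ \cJ(V,D'|_V)\subseteq\cJ\bigl(D'+(1-\varepsilon)V\bigr)\cdot\mathcal O_V . \]
Near $p$, apply it successively to the hypersurfaces $F_i=0$. Then restrict further to a general smooth curve $\Theta\subset Y$ through $p$, on which $G$ vanishes to order $k'$. We obtain $\mathfrak m_p^e\subseteq\cJ(D)\cdot\mathcal O_{\Theta,p}$. So $\cJ(D)$ has a local section of order at most $e$.

\smallskip
\emph{Global generation.} Let $\mathbf n$ be the multidegree of $D$, rounded down, and let $\mathcal F=\cJ(D)(\mathbf n)$. For $\mathbf u\in\{0,1\}^m$, the class $\mathbf n-\mathbf u-K_W-D$ is ample. So $\mathcal F(-\mathbf u)$ has no higher cohomology, by Nadel vanishing \cite[Thm.~9.4.8]{Laz}.

The diagonal of $W\times W$ has a Koszul resolution whose terms are sums of the bundles $\mathcal O(-\mathbf u)\boxtimes\mathcal O(-\mathbf u)$. It stays exact after tensoring with the pullback of $\mathcal F$ from the second factor, because the diagonal is flat over that factor. Pushing forward to the first factor shows that $H^0(\mathcal F)\otimes\mathcal O_W\to\mathcal F$ is surjective.

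Thus there is a polynomial of weight at most $(4e^2+1)\Lambda$ whose order lies between $1$ and $e$. Applying at most $e-1$ of the derivations $\partial_j$, we get a polynomial $F$ of order exactly $1$.
\end{proof}

We now set up the induction that proves Theorem~\ref{T:FF}. Let $f$ be as in that theorem. Let $X\subset\PP^1(K)$ be a finite set of at least three points, to be specified later, and conjugate $f$ so that three chosen points of $X$ are constant. We assume that $\hh\le h$ on $X$ in this coordinate.

After a general constant change of coordinate, $\infty\notin X$ and $f=P/Q$ with $Q$ monic of degree $d$. Let $a\in K^{2d+1}$ be the vector of the remaining coefficients. Since $a$ is not constant, $\gamma\le h$. Choose $u\in K$ of degree $\gamma$. We replace $K$ by its subfield $\C(u,a,X)$, and $\gamma$ by the new degree of $u$. This divides all degrees and heights by the same number. Fix $H$ with $h\le H\ll h$ that bounds the degrees of the points of $X$.

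A \emph{presentation} consists of two things. The first is a list of $m$ elements of $K$, made up of $u$, the entries of $a$, and some points of $X$, with repetitions allowed. It maps $B$ onto a curve $\Gamma\subset\A^m$. The second is a system of polynomials $F_i$ that cut out a variety $Y$ along $\Gamma$. We give $u$ the weight $\gamma$ and the other coordinates the weight $H$. The \emph{complexity} of the presentation is
\[ \kappa=\log(16\gamma)+m+H^{-1}\sum_i\wt(F_i). \]
If a coordinate $z_j$ comes from a point $x$ with $f(x)\in X$, we may adjoin the coordinate $f(x)$ and the equation $Q(z_j)z_{m+1}=P(z_j)$. This changes $Y$ birationally and adds $O(1)$ to $\kappa$.

Suppose that $e=\dim Y\ge2$. Number the coordinates so that $u=z_1,z_2,\dots,z_e$ are algebraically independent on $Y$. Take the component through a very general point of the fiber of $(z_1,\dots,z_{e-1})\colon Y\to\A^{e-1}$, and call its smooth projective model $B'$ a \emph{slice}. The coordinates $a$ define a map of degree $d$ over $\C(B')$. Since $\Gamma\subset Y$, this map is not Latt\`es, and points that are distinct on $\Gamma$ are distinct on $B'$. We write $g'$, $h'$ and $\hh'$ for the invariants on $B'$. We need two observations.

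\begin{enumerate}[(A)]
\item \emph{If every point coordinate has $\hh'\le h'$, then $h'\ge1$ and $g'\ll\kappa h'$.}

Indeed, $u$ is constant on $B'$ and every other coordinate has degree $\ll h'$. Some coordinate is not constant, so $h'\ge1$. Now apply Lemma~\ref{L:adjunction} to the $F_i$ and the $e-1$ linear equations of the fiber.

\item \emph{Suppose that a point coordinate $y$ has $d^k\hh'(y)>h'$. Then, by adjoining $k+O(\log2\gamma)$ iterates of $y$ and one further equation, we get a presentation of dimension $e-1$ and complexity $\ll\kappa+k$, provided that these iterates lie in $X$.}

Indeed, $f^{k+j}(y)$ has degree at least $(d^j-O(1))\max(h',1)$ on $B'$. This is at least $\gamma$ for some $j\ll\log2\gamma$. So $(z_1,\dots,z_{e-1},f^{k+j}(y))$ is generically finite of degree at least $\gamma$ on $Y$, and Lemma~\ref{L:cut} applies.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{T:FF}, parts \textup{(1)} and \textup{(3)}]
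Let $x_i=f^i(x)$, and suppose that $x_0,\dots,x_n$ are distinct, with $n\ge2$. Conjugate $f$ so that $x_0,x_1,x_2$ are constant. We claim that
\begin{equation}\label{E:claim}
 \hh(x_n)\le h\quad\Longrightarrow\quad n\ll\log2\gamma .
\end{equation}
This gives (1). For an infinite orbit it gives $\hh(x)>d^{-n}h\ge d^{-n}h_{\min}(f)$ for some $n\ll\log2\gamma$, which is (3).

To prove \eqref{E:claim}, take $X=\{x_0,\dots,x_n\}$. Start with the coordinates $u,a,x_0,x_1,x_2$. Impose the three equations that fix the values of the $x_i$, and the two equations $Q(x_i)x_{i+1}=P(x_i)$. The latter are independent linear conditions on the coefficients of $P$. This presentation has dimension $2d$ and complexity $\ll\log2\gamma$. All later presentations will have point coordinates $x_0,\dots,x_L$ with $L\le\kappa$.

Suppose that $\dim Y\ge2$, and let $k=\lceil A\kappa\rceil$ for a large constant $A=A(d)$. If $n$ is smaller than the number $k+O(\log2\gamma)$ of iterates needed in (B), then $n\ll\kappa$ and we stop. Otherwise take a slice. If $\hh'(x_k)\le h'$, then $g'\ll\kappa h'$ by (A). Proposition~\ref{P:genus}(2), applied on $B'$ to the first $\lfloor k/2\rfloor$ points of the orbit, then gives $k\ll\kappa$ with a constant independent of $A$. This is false for large $A$. So $d^k\hh'(x_0)>h'$, and (B) lowers the dimension while multiplying $\kappa$ by a bounded factor.

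There are fewer than $2d$ steps, so $\kappa\ll\log2\gamma$ throughout. If we never stop, we reach $Y=\Gamma$. Since $K=\C(u,a)$, this curve is birational to $B$, and Lemma~\ref{L:adjunction} gives $g\ll\kappa h$. Proposition~\ref{P:genus}(2), applied to the first $\lfloor n/2\rfloor$ points, gives $n\ll\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:FF}, part \textup{(2)}]
Take $X=\PrePer(f,K)$, which is finite by (1). We may assume that $\#X\ge3$. Let $X_0$ consist of the three constant points, the critical points in $X$, and one point from each cycle in $X$ with multiplier $1$. By Fatou's theorem there are at most $2d-2$ such cycles.

For a forward invariant set $X_1$ with $X_0\subset X_1\subset X$, take a coordinate $z_x$ for each $x\in X_1$. Fix the values of the three constant points, and impose
\begin{equation}\label{E:graph}
 Q(z_x)\,z_{f(x)}=P(z_x)\qquad(x\in X_1\setminus X_0).
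\end{equation}
The Jacobian matrix of \eqref{E:graph} with respect to the $z_x$ with $x\notin X_0$ is invertible along $\Gamma$. Indeed, a vector $(\beta_x)$ in its kernel, extended by zero on $X_0$, satisfies $\beta_{f(x)}=f'(x)\beta_x$ for $x\notin X_0$. It vanishes on the cycles that avoid $X_0$, since their multipliers are not $1$. It then vanishes everywhere, since $f'(x)\ne0$ outside $X_0$. For the same reason, enlarging $X_1$ replaces $Y$ by a generically finite cover.

We start with $X_1$ equal to the union of the orbits of $X_0$. This presentation has dimension at most $6d$, and by (1) it has complexity $\ll\log2\gamma$. The point coordinates of all later presentations will be those of some $X_1$, together with iterates $f^i(z_y)$ with $y\in X_0$ and $i\le\kappa$.

Suppose that $\dim Y\ge2$, and let $A=A(d)$ be large. If $\#X<A\kappa\log\kappa$, we stop. Otherwise, by (1), there is a forward invariant set $X_2$ with $X_1\subset X_2\subset X$, whose size $N$ satisfies
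\[ A\kappa\log\kappa\le N\le A\kappa\log\kappa+O(\kappa). \]
It gives a cover $Y_2\to Y$ of complexity $\ll N$. Take slices $B''\to B'$ of $Y_2$ and $Y$ for the same $z_1,\dots,z_e$. There are three cases.
\begin{itemize}
\item If $d^N\hh'(z_y)>h'$ for some $y\in X_0$, apply (B) to $Y$.
\item If $B''\to B'$ has degree at least $\gamma$, apply Lemma~\ref{L:cut} to $Y_2$.
\item Suppose that neither holds. By \eqref{E:graph}, on $B''$ each $z_x$ with $x\in X_2$ is preperiodic or is an iterated preimage of some $z_y$ with $y\in X_0$. So, with double primes for the invariants on $B''$, these $N$ distinct points satisfy $\hh''\le d^{-N}h''$. The hypothesis of (A) also holds on $B'$, so $g'\ll\kappa h'$. Since $d^N\ge\gamma$, Lemma~\ref{L:tower}(2) gives $g''\ll\kappa h''$. Proposition~\ref{P:genus}(1) now gives $N/\log N\ll\kappa$, which is false for large $A$.
\end{itemize}
So we can lower the dimension, and the new complexity is $\ll\kappa\log\kappa$. Hence
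\[ \kappa\ll\log(2\gamma)\,(\log\log(16\gamma))^{6d} \]
throughout.

If we never stop, we reach $Y=\Gamma$. The field $\C(\Gamma)$ contains $u$ and $a$. So $K$ is an extension of it of degree at most $\gamma$, generated by preperiodic points. Lemmas~\ref{L:adjunction} and~\ref{L:tower}(2) give $g\ll\kappa h$, and Proposition~\ref{P:genus}(1) applies to $X$. In all cases $\#X\ll\kappa\log\kappa$.
\end{proof}

\section{Sharpness of the bounds}\label{S:sharp}

The logarithms in both theorems cannot be improved. Fix $n$, let $t$ be a large integer, and let $x$ have exact period $n$ under $f(z)=z^d+t$. Over $K=\Q(x)$ this map has good reduction at every finite place, so $s\le[K:\Q]\le d^n$. Thus there are cycles of length at least $\log_ds$ with $\fh(f)$ arbitrarily large. If instead $t$ is an indeterminate, then $\C(t,x)$ has gonality at most $d^n$, and we get a cycle of length at least $\log_d\gamma$.

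Some height condition is necessary in Theorem~\ref{T:NF}. Fix a prime $p\nmid d$ and take $f(z)=z^d$ over the field of $p^k$th roots of unity. Then $s\le p^k$. A primitive $p^k$th root of unity has period equal to the order of $d$ modulo $p^k$, which is $\gg_pp^k$. We do not know whether the threshold $(2s)^C$ can be replaced by one that depends only on $d$.

Finally, the Latt\`es maps must be excluded from Theorem~\ref{T:FF}. For an odd prime $p$, the modular curve $X_1(p^k)$ has gonality at most $p^{2k}$. Over its function field, the Latt\`es map induced by doubling has a rational cycle of length $\gg_pp^k$. By Theorem~\ref{T:FF}, among non-isotrivial maps of a given degree only Latt\`es maps can have rational cycles whose length grows faster than the logarithm of the gonality.

\end{document}
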